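\documentclass[a4paper,11pt]{article}

\usepackage{theorem}
\usepackage{amsmath,amssymb}

\theorembodyfont{\sl}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}

\renewcommand{\AA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\Sym}{\mathop{\mathrm{Sym}}\nolimits}
\newcommand{\Res}{\mathop{\mathrm{Res}}\nolimits}
\newcommand{\rank}{\mathop{\mathrm{rank}}\nolimits}
\newcommand{\qed}{\hfill$\blacksquare$}

\begin{document}
\title{Jet differentials and polynomial bounds for curves of small genus on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
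\maketitle

\section{Introduction}\label{sect:intro}

A smooth complex projective surface $X$ of general type is expected to
contain only finitely many rational and elliptic curves: this is the
two-dimensional case of a conjecture of Lang~\cite{lang}. More
generally, the curves of any given geometric genus should form a
bounded family.

Bogomolov~\cite{bog77} proved both statements when $c_1^2>c_2$, and
Miyaoka~\cite{miy} made his result effective. The method applies
whenever the cotangent bundle is big: see~\cite{rr} for further
examples. It is also known that the \emph{smooth} rational and elliptic
curves are finite in number~\cite{lm}, and that a very general surface
of degree at least~$5$ in $\PP^3$ has no rational or elliptic
curves~\cite{xu}. None of these results controls the singular rational
curves on, say, an arbitrary smooth quintic surface.

Without finiteness, one may ask how quickly the number of such curves
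can grow with the degree. For rational curves, B\'ezout's theorem
applied to the coefficients of a parametrisation gives an exponential
bound, and we know of no earlier subexponential bound that is valid for
all surfaces of general type. We show that the growth is always at most
polynomial, with an exponent that does not depend on the surface.
Throughout, a curve $\Gamma$ on a surface is reduced and irreducible,
and $g(\Gamma)$ is its geometric genus.

\begin{introthm}\label{thm:main}
Let $X$ be a minimal surface of general type. There is a constant $C$
such that, for every $d\ge 1$, at most $Cd^{700000}$ curves
$\Gamma\subset X$ satisfy
\[
4\cdot 10^5\,(2g(\Gamma)-2)<K_X\cdot\Gamma\le d.
\]
In particular $X$ contains at most $Cd^{700000}$ rational or elliptic
curves of canonical degree at most~$d$.
\end{introthm}

The same bound therefore holds for the curves of any fixed genus, once
a bounded family has been removed. If $X$ is defined over a number
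field, it also bounds the degree of the field of definition of each
of these curves, since Galois conjugation permutes them. We have made no
attempt to optimise the numerical constants.

If we allow the exponent to vary, then we need no assumption on the
surface, and we can also include a boundary. Let $D$ be a simple normal
crossing divisor on $X$, possibly empty. For a curve
$\Gamma\not\subset D$ with normalisation
$\nu\colon\widetilde\Gamma\to X$ we put
\[
e(\Gamma)=2g(\Gamma)-2+\#\nu^{-1}(D).
\]

\begin{introthm}\label{thm:pairs}
Let $X$ be any smooth complex projective surface, $D$ a simple normal
crossing divisor and $H$ an ample divisor. For every $\delta>0$ there
are positive constants $\epsilon$, $A$ and $C$ such that, for every
$d\ge1$, at most $Cd^A$ curves $\Gamma\not\subset D$ satisfy
\[
H\cdot\Gamma\le d,\qquad (K_X+D)\cdot\Gamma\ge\delta\,H\cdot\Gamma,
\qquad e(\Gamma)\le\epsilon\,H\cdot\Gamma.
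\]
\end{introthm}

This gives a counting version of the Lang--Vojta conjecture on integral
points over function fields, for all constant surfaces of log general
type.

\begin{introcor}\label{cor:integral}
Suppose that $K_X+D$ is big. Then there are constants $A$ and $C$ such
that, for every $d\ge 1$:
\begin{itemize}
\item at most $Cd^A$ curves $\Gamma\not\subset D$ have $e(\Gamma)\le0$
  and $H\cdot\Gamma\le d$; and
\item if $U$ is a smooth quasi-projective curve, then the images of
  degree at most $d$ of nonconstant morphisms $U\to X\smallsetminus D$
  number at most $Cd^A$, apart from a bounded family that depends on $U$
  but not on~$d$.
\end{itemize}
\end{introcor}

For example, this applies to the complement of every smooth plane
curve of degree at least~$4$. For plane quartics the degree bound
predicted by Lang and Vojta is known if the quartic consists of a conic
and two lines~\cite{cz}, or if it is very general~\cite{cry}.
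\medskip

The proofs have two parts. One is the existence of jet differentials,
which shows that all the curves in question satisfy a single algebraic
differential equation. This goes back to Green and
Griffiths~\cite{gg}, and the twisted form that we use is, for
$D=\emptyset$, a case of a theorem of Demailly~\cite{dem11}. We include
a short proof for logarithmic surfaces, based on Demailly's
probabilistic point of view.

The other part is the count of solutions. For an equation of order one,
Bogomolov could appeal to the finiteness theorem for algebraic leaves
of a foliation on a surface~\cite{jou}. That theorem has no analogue in
higher order, and we replace it by the following result, which is
stated in full as Theorem~\ref{thm:count}.

\begin{introthm}\label{thm:introcount}
A nonzero twisted jet differential of order $k$ annihilates at most
$O(d^{7k})$ curves $\Gamma$ of degree at most $d$ with
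$(K_X+D)\cdot\Gamma>e(\Gamma)$.
\end{introthm}

The point is that a solution is determined by $k$ initial values,
however large its degree. We separate the curves that we want to count
by equations of degree $O(d^7)$ in these initial values, and so apply
B\'ezout's theorem in a space of fixed dimension. The equations come
from two classical sources. Algebraic solutions are detected by
Wronskians, as in the theory of extactic curves~\cite{per}, and a drop
in the genus is detected by Zariski's discriminant criterion for
equisingularity~\cite{zar}.

We do not prove Lang's conjecture, and Theorem~\ref{thm:introcount}
cannot be improved to a finiteness statement. Indeed, let $X$ be a
compact quaternionic Shimura surface, uniformised by $\HH\times\HH$ with
coordinates $z$ and $w$. The difference of the Schwarzian derivatives of
$z$ and $w$, multiplied by $(z'w')^2$, is a twisted jet differential of
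order~$3$ that annihilates all Shimura curves. These curves have
$K_X\cdot\Gamma=4g(\Gamma)-4$, and there can be infinitely many of
them~\cite{acg}.

The scheme of first finding a differential equation and then counting
its solutions of small degree is also familiar in list decoding: it is
used for multiplicity codes in~\cite{kop}, and in the recent ``hidden
derivative'' approach to Reed--Solomon codes. Over number fields,
sparsity has been studied as a substitute for the Lang--Vojta
conjecture in~\cite{elv}, by different methods.

\section{Rigid curves}\label{sect:rigid}

In this section and the next we fix a smooth projective surface $X$, a
simple normal crossing divisor $D$ and a very ample divisor $H$.

\begin{definition}\label{def:rigid}
A curve $\Gamma\not\subset D$ is called \emph{rigid} if
$(K_X+D)\cdot\Gamma>e(\Gamma)$.
\end{definition}

We recall the bundle $E_{k,m}$ of logarithmic jet differentials of
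order $k$ and weight $m$ from \cite{gg} and~\cite{dl}. Take local
coordinates $z_1$, $z_2$ in which $D$ is a union of coordinate axes, and
put $w_i=\log z_i$ if $z_i=0$ is part of $D$ and $w_i=z_i$ otherwise.
Then $E_{k,m}$ is freely generated over $\cO_X$ by the monomials
\begin{equation}\label{eq:monomials}
\prod_{i=1}^2\prod_{j=1}^k(d^jw_i)^{l_{ij}},\qquad \sum_{i,j}jl_{ij}=m,
\end{equation}
and the transition functions are given by the chain rule. It has a
filtration whose graded pieces are
\begin{equation}\label{eq:graded}
\bigotimes_{j=1}^k\Sym^{l_j}\Omega_X(\log D),\qquad \sum_j jl_j=m.
\end{equation}
There is a similar bundle on the curve $\widetilde\Gamma$, with the
reduced boundary $\nu^{-1}(D)$, and jet differentials pull back
under~$\nu$. If $L$ is a line bundle, we say that a section of
$E_{k,m}\otimes L$ \emph{annihilates} $\Gamma$ if its pullback is zero.

\begin{theorem}\label{thm:count}
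Let $L$ be a line bundle on $X$ and let $\omega$ be a nonzero section
of $E_{k,m}\otimes L$. There is a constant $C$ such that, for every
$d\ge1$, the section $\omega$ annihilates at most $Cd^{7k}$ rigid curves
$\Gamma$ with $H\cdot\Gamma\le d$.
\end{theorem}

We shall complete the proof in Section~\ref{sect:equations}. Here we
establish the facts about rigid curves that it requires, starting with
the standard lemma that explains the name.

\begin{lemma}\label{lem:family}
Let $\cS\to T$ be a smooth proper family of connected curves over a
disc, and let $\Phi\colon\cS\to X$ be a holomorphic map such that
$\Phi^{-1}(D)$ is, as a set, a union of disjoint sections. If $\Phi$
restricts on the central fibre to the normalisation of a rigid curve
$\Gamma$, then $\Phi(\cS)=\Gamma$.
\end{lemma}

\noindent{\it Proof.\/} Suppose not. Then $\Phi$ has rank~$2$ at a
general point. Let $\Sigma$ be the reduced divisor $\Phi^{-1}(D)$.
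Pulling back logarithmic $2$-forms gives a nonzero homomorphism
\[
\Phi^*\cO_X(K_X+D)\longrightarrow\cO_\cS(K_\cS+\Sigma),
\]
which remains nonzero on a general fibre. The degrees of these line
bundles are the same on all fibres, and on the central fibre they are
$(K_X+D)\cdot\Gamma$ and $e(\Gamma)$. Hence
$(K_X+D)\cdot\Gamma\le e(\Gamma)$, a contradiction. \qed\smallskip

\begin{lemma}\label{lem:finite}
There are only finitely many rigid curves of each degree.
\end{lemma}

\noindent{\it Proof.\/} The curves of a given degree form a bounded
family. If infinitely many were rigid, then rigid curves would be
Zariski dense in some irreducible subvariety $V$ of the Hilbert scheme
with $\dim V>0$. After replacing $V$ by a smooth dense open subset, we
may assume that the normalisation of the universal curve is smooth over
$V$, that its fibres are the normalisations of the curves, and that the
reduced preimage of $D$ is finite and \'etale over $V$. A small disc in
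$V$ centred at a rigid curve now contradicts Lemma~\ref{lem:family}.
\qed\smallskip
\medskip

To make this quantitative we pass to plane curves. Choose a finite
morphism $\pi\colon X\to\PP^2$ with $\pi^*\cO(1)=\cO_X(H)$, and a reduced
effective divisor $\Delta\subset\PP^2$ that contains the branch locus of
$\pi$ and $\pi(D)$. The rigid curves are countable by
Lemma~\ref{lem:finite}, so there is a point $o\in\PP^2$ lying neither on
$\Delta$ nor on the image of any rigid curve. We take affine coordinates
$x$, $y$ in which $o$ is the common point at infinity of the lines
$x=\text{const}$. Thus $x$ is the projection from~$o$.

Let $B(x,y)$ be the equation of $\Delta$, which we may take to be monic
in~$y$. If $\Gamma$ is rigid and $\pi(\Gamma)$ has degree $n$, then
$n\le H\cdot\Gamma$ and the monomial $y^n$ occurs in the equation of
$\pi(\Gamma)$. Each plane curve is the image of at most $H^2$ curves
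on~$X$.

For a polynomial $F(x,y)$ of degree at most $n$ we put
\[
R(F)=\Res_y\Bigl(FB,\frac{\partial(FB)}{\partial y}\Bigr)\in\CC[x],
\]
where $FB$ is regarded as having degree $n+\deg B$ in $y$. Then $R(F)$
has degree $O(n^2)$ in $x$, and its coefficients are polynomials of
degree $O(n)$ in the coefficients of~$F$.

\begin{proposition}\label{prop:discriminant}
Let $F_z$ be an algebraic family of polynomials of degree $n$,
parametrised by the points $z$ of an irreducible variety $V$. Suppose
that
\begin{enumerate}
\item the coefficient of $y^n$ in $F_z$ is nowhere zero;
\item each $R(F_z)$ is nonzero, and its degree and its number of
  distinct roots do not depend on $z$; and
\item for some $z_0\in V$, the polynomial $F_{z_0}$ is the irreducible
  equation of the image of a rigid curve $\Gamma$.
\end{enumerate}
Then every $F_z$ is a scalar multiple of $F_{z_0}$.
\end{proposition}

\noindent{\it Proof.\/} Any point of $V$ can be joined to $z_0$ by an
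irreducible curve. By normalising that curve, we see that it is enough
to treat a holomorphic family $F_t$ over a small disc $T$, with
$F_0=F_{z_0}$.

By~(2), the distinct roots of $R(F_t)$ are holomorphic functions of $t$
that never collide. Together with $x=\infty$ they form a union $\Sigma_0$
of disjoint sections of $\PP^1\times T\to T$.

Let $Y\subset X\times T$ be the preimage under $\pi$ of the family of
projective plane curves $F_t=0$. By~(1), none of these plane curves
passes through $o$, so $(x,t)$ defines a finite map
$Y\to\PP^1\times T$. If $(x,t)\notin\Sigma_0$, then the polynomial
$F_t(x,y)B(x,y)$ in $y$ has distinct roots. So the roots of $F_t(x,y)$
are simple, and they give points outside $\Delta$. It follows that over
the complement of $\Sigma_0$ the space $Y$ is an unramified covering,
and does not meet $D\times T$.

Near a point of $\Sigma_0$ take coordinates $(v,t)$ in which $\Sigma_0$
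is $v=0$. A finite covering of the locus $v\ne0$ in a bidisc is a
disjoint union of coverings of the form $w^a=v$. Therefore the
normalisation $\widetilde Y$ of $Y$ is smooth and proper over $T$, and
the reduced preimage of $\Sigma_0$ in $\widetilde Y$ is a union of
disjoint sections. Since $T$ is simply connected, each connected
component of $\widetilde Y$ has connected fibres.

Now $\Gamma\times\{0\}\subset Y$, so there is a component $\cS$ of
$\widetilde Y$ whose central fibre is $\widetilde\Gamma$. Let
$\Phi\colon\cS\to X$ be the natural map. The divisor $\Phi^{-1}(D)$ lies
over $\Sigma_0$, so it is a union of some of the sections. By
Lemma~\ref{lem:family}, every fibre of $\cS$ maps onto $\Gamma$. Hence
$F_0$ divides $F_t$, and the two have the same degree. \qed\smallskip

\section{Differential equations}\label{sect:equations}

We keep the notation of Section~\ref{sect:rigid} and fix $\omega$ as in
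Theorem~\ref{thm:count}. Implied constants in this section may depend
on $X$, $D$, $\pi$, $B$ and $\omega$, but on nothing else. We may assume
that $d$ is an integer.

If $\Gamma$ is rigid then $x$ is nonconstant on $\Gamma$, so
$\pi(\Gamma)$ is the graph of an algebraic function $y(x)$. We first
convert $\omega$ into an ordinary differential equation for these
functions.

\begin{lemma}\label{lem:ode}
There is a nonzero polynomial $P\in\CC[x,y_0,\ldots,y_k]$ such that
\[
P\bigl(x,y(x),y'(x),\ldots,y^{(k)}(x)\bigr)=0
\]
for all but finitely many of the rigid curves annihilated by $\omega$.
\end{lemma}

\noindent{\it Proof.\/} After trivialising $L$ on a dense open set, we
may regard $\omega$ as a nonzero polynomial in $d^jx$ and $d^jy$, for
$1\le j\le k$, with coefficients in $\CC(X)$. Make the substitution
\[
dy=y_1\,dx,\qquad d^2y=y_2(dx)^2+y_1\,d^2x,\qquad\ldots
\]
prescribed by the chain rule. It is invertible once $dx$ has been
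inverted, so the result is a nonzero polynomial in the $d^jx$ and the
$y_j$. Let $P_1\in\CC(X)[y_1,\ldots,y_k]$ be a nonzero coefficient of
some monomial in the $d^jx$.

At a general point of $\widetilde\Gamma$ the monomials in the $d^jx$ are
linearly independent. So if $\omega$ annihilates $\Gamma$, then $P_1$
vanishes on $\Gamma$ when we put $y_j=y^{(j)}(x)$. Here we exclude the
finitely many curves along which the trivialisation or the coefficients
are not defined.

By clearing denominators we may assume that the coefficients of $P_1$
lie in the coordinate ring of $\pi^{-1}(\AA^2)$, which is finite and
locally free over $\CC[x,y]$. The norm of $P_1$ is then a nonzero
element of $\CC[x,y,y_1,\ldots,y_k]$ that is divisible by $P_1$. We take
it as $P$, with $y_0=y$. \qed\smallskip
\medskip

Next we arrange that solutions are determined by initial values. Given
a solution $y(x)$, consider those nonzero iterated partial derivatives
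of $P$ with respect to $y_0,\ldots,y_k$, including $P$ itself, that
vanish on it. Choose one, $Q$, of least degree. It is not a polynomial in
$x$ alone, so there is a largest index $p\le k$ such that $y_p$ occurs in
$Q$. By minimality, $S=\partial Q/\partial y_p$ does not vanish
identically on the solution.

There are only finitely many possibilities for $Q$. So we may fix $Q$,
and count the plane curves that give rise to it. Define a derivation
$\xi$ of $\CC[x,y_0,\ldots,y_p,u]$ by $\xi(x)=1$, by $\xi(y_j)=y_{j+1}$
for $j<p$, and by
\[
\xi(y_p)=-u\Bigl(\frac{\partial Q}{\partial x}
+\sum_{j<p}y_{j+1}\frac{\partial Q}{\partial y_j}\Bigr),
\qquad \xi(u)=-u^2\xi(S).
\]
If we substitute $y_j=y^{(j)}(x)$ and $u=1/S$ for any one of our
solutions, then $\xi$ becomes $d/dx$.

For a given $d$, only finitely many plane curves are being counted, by
Lemma~\ref{lem:finite}. Choose $x_0\in\CC$ such that each of them has a
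holomorphic branch $y(x)$ near $x_0$ with $S\ne0$ at $x_0$, and select one
such branch for each curve. Its initial values give a point of
\[
Z=\{(y_0,\ldots,y_p,u)\in\AA^{p+2}\mid Q|_{x=x_0}=0,\ uS|_{x=x_0}=1\},
\]
which we call a \emph{marked point}. The derivation $\xi$ recovers the
Taylor series of the branch from this point, so different plane curves
give different marked points. The components of $Z$ have dimension $p$,
and the sum of their degrees is at most $(\deg Q)^2$, independently of
$x_0$ and~$d$.

For $0\le n\le d$ and $z\in Z$, let $M_n(z)$ be the linear map
\[
F\longmapsto\bigl((\xi^rF)(x_0,z)\bigr)_{0\le r\le d^2}
\]
on the space of polynomials $F(x,y_0)$ of degree at most $n$. Each
application of $\xi$ raises degrees by a bounded amount. So, in the
basis of monomials, $M_n$ is a matrix with $O(d^2)$ rows and columns
whose entries are polynomials of degree $O(d^2)$ in $z$. Its minors
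therefore have degree $O(d^4)$.

\begin{lemma}\label{lem:kernel}
If $z$ is a marked point, then the kernel of $M_n(z)$ consists of the
polynomials of degree at most $n$ that vanish on the corresponding
plane curve.
\end{lemma}

\noindent{\it Proof.\/} A polynomial $F$ is in the kernel if and only if
$F(x,y(x))$ vanishes to order greater than $d^2$ at $x_0$. Both $F$ and
the curve have degree at most $d$, and the curve is irreducible, so the
claim follows from B\'ezout's theorem. \qed\smallskip
\medskip

The following proposition is the main step. It is essential that the
bound in it does not depend on the degree of $W$.

\begin{proposition}\label{prop:hypersurface}
For every irreducible closed subvariety $W\subset Z$ there is a
polynomial $\Theta$ of degree $O(d^7)$, not identically zero on $W$,
that vanishes at all but at most one of the marked points of $W$.
\end{proposition}

\noindent{\it Proof.\/} By Lemma~\ref{lem:kernel}, the map $M_d(z)$ is
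not injective at any marked point. So if it is injective at the generic
point of $W$, we may take $\Theta$ to be a suitable maximal minor.

Otherwise let $n\le d$ be the least integer such that $M_n$ is not
injective at the generic point of $W$. We have $n\ge1$, because $M_0$ is
injective everywhere. Choose a maximal minor $\Theta_1$ of $M_{n-1}$
that is not identically zero on $W$. By Cramer's rule there is a
polynomial $F_z(x,y)$ of degree at most $n$, whose coefficients are zero
or minors of $M_n(z)$ up to sign, which lies in the kernel of $M_n(z)$
for all $z\in W$ and is nonzero for general $z\in W$. Let $\Theta_2$ be
a coefficient of $F_z$ that is not identically zero on $W$.

Suppose that $z\in W$ is a marked point at which
$\Theta_1\Theta_2\ne0$. By Lemma~\ref{lem:kernel}, the corresponding
plane curve has degree at least $n$ and its equation divides $F_z$. So
$F_z$ is its equation. In particular $F_z$ is irreducible, and the
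coefficient $\Theta_3$ of $y^n$ in $F_z$ does not vanish at $z$. We may
assume that the finitely many components of $\Delta$ were discarded
before the marked points were chosen. Then $F_zB$ is squarefree, and so
$R(F_z)\ne0$.

If there is no such marked point, we take $\Theta=\Theta_1\Theta_2$. If
there is one, then neither $\Theta_3$ nor $R(F_z)$ is identically zero
on $W$. Let $r$ be the degree of $R(F_z)$ at the generic point of $W$,
and let $\Theta_4$ be its coefficient of $x^r$. For a polynomial $R$ of
degree $r\ge1$ with $s$ distinct roots, the Sylvester matrix of $R$ and
$R'$ has rank
\[
2r-1-\deg\gcd(R,R')=r-1+s.
\]
Form this matrix for $R(F_z)$. Let $\Theta_5$ be a minor of it, not
identically zero on $W$, whose size is the generic rank on $W$. If $r=0$
we put $\Theta_5=1$.

Now take $\Theta=\Theta_1\Theta_2\Theta_3\Theta_4\Theta_5$. The
coefficients of $F_z$ have degree $O(d^4)$ in $z$, so those of $R(F_z)$
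have degree $O(d^5)$. The Sylvester matrix has size $O(d^2)$, and hence
$\Theta$ has degree $O(d^7)$.

On the open set $V\subset W$ where $\Theta\ne0$, the family $F_z$
satisfies conditions~(1) and~(2) of
Proposition~\ref{prop:discriminant}. If $V$ contains a marked point then
(3) holds too, so all the $F_z$ with $z\in V$ are proportional. Thus all
the marked points in $V$ correspond to the same plane curve, and there
is only one of them. \qed\smallskip
\medskip

Let $b=O(d^7)$ be the bound in Proposition~\ref{prop:hypersurface}. We
claim that every irreducible closed subvariety $W\subset Z$ contains at
most
\[
(1+b+\cdots+b^{\dim W})\deg W
\]
marked points. This is clear if $W$ is a point. Otherwise all but at
most one of them lie in $W\cap\{\Theta=0\}$. The components of that set
have dimension $\dim W-1$ and total degree at most $b\deg W$, so the
claim follows by induction.

Applying the claim to the components of $Z$, we find that there are
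$O(d^{7p})$ marked points. Since $p\le k$, and each marked point accounts
for at most $H^2$ curves on $X$, this proves Theorem~\ref{thm:count}.

\section{Existence of jet differentials}\label{sect:jets}

It remains to find a jet differential to which
Theorem~\ref{thm:count} can be applied. We use the usual vanishing
criterion.

\begin{lemma}\label{lem:vanishing}
Let $N$ be a $\QQ$-divisor on $X$ with $mN$ integral, and let
$\Gamma\not\subset D$ be a curve such that
\[
\max\{e(\Gamma),0\}+N\cdot\Gamma<0.
\]
Then every section of $E_{k,m}(mN)$ annihilates $\Gamma$.
\end{lemma}

\noindent{\it Proof.\/} By the analogue of~\eqref{eq:graded} for
$\widetilde\Gamma$, the pullback is a section of a bundle filtered by
line bundles of degree $l\,e(\Gamma)+mN\cdot\Gamma$ with $0\le l\le m$.
All these degrees are negative. \qed\smallskip
\medskip

By resolving a rational section of the projectivisation of
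$\Omega_X(\log D)$, we obtain a birational morphism
$\sigma\colon X'\to X$ from a smooth projective surface such that
$\sigma^*\Omega_X(\log D)$ is an extension of two line bundles, with
classes $L_1$ and $L_2$. Pulling back by $\sigma$ does not change the
cohomology of a vector bundle, and we omit $\sigma^*$ from the notation.
Thus $L_1+L_2=K_X+D$.

Fix $k$ and a $\QQ$-divisor $N$ on $X$. In what follows $m$ tends to
infinity through values for which $mN$ is integral. On $X'$ the bundle
$E_{k,m}(mN)$ is filtered by line bundles, one for each
monomial~\eqref{eq:monomials}. If we put $t_{ij}=jl_{ij}/m$, then the
class of this line bundle is $mM(t)$, where
\[
M(t)=\sum_{i,j}t_{ij}v_{ij},\qquad v_{ij}=\frac1jL_i+N.
\]
As $m\to\infty$ the points $t$ become equidistributed in the simplex
$t_{ij}\ge0$, $\sum t_{ij}=1$. We write $\langle\ \rangle$ for the mean
over this simplex. Since there are $2k$ coordinates, we have
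\begin{equation}\label{eq:moments}
\Bigl\langle\sum t_{ij}a_{ij}\Bigr\rangle=\frac{\sum a_{ij}}{2k},
\qquad
\Bigl\langle\bigl(\sum t_{ij}a_{ij}\bigr)^2\Bigr\rangle
=\frac{(\sum a_{ij})^2+\sum a_{ij}^2}{2k(2k+1)}
\end{equation}
for any numbers or divisor classes $a_{ij}$. By Riemann--Roch,
\begin{equation}\label{eq:chi}
\lim_{m\to\infty}\frac{\chi(E_{k,m}(mN))}{m^2\rank E_{k,m}}
=\frac12\langle M^2\rangle.
\end{equation}
We put $h_k=\sum_{j\le k}1/j$ and $s_k=\sum_{j\le k}1/j^2$, so that
$s_k<1.645$.

\begin{proposition}\label{prop:anysurface}
Let $H$ be ample and let $\eta>0$ be rational. If $k$ is sufficiently
large and
\[
N=\frac{h_k}{2k}(\eta H-K_X-D),
\]
then $E_{k,m}(mN)$ has a nonzero section for some $m>0$.
\end{proposition}

\noindent{\it Proof.\/} In this proof the implied constants do not
depend on $k$ or $m$. We can write
\[
M(t)=\frac{\eta h_k}{2k}H+u_1L_1+u_2L_2,\qquad
u_i=\sum_j\frac{t_{ij}}j-\frac{h_k}{2k}.
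\]
By~\eqref{eq:moments} we have $\langle u_i\rangle=0$ and
$\langle u_i^2\rangle\le s_k/4k^2$. Hence
\[
\langle M^2\rangle=\frac{\eta^2h_k^2H^2+O(1)}{4k^2}.
\]

To bound $h^2$, fix a very ample divisor $H'$ on $X'$. If $G$ is a
divisor with $G\cdot H'\le a$ and $a\ge0$, then restricting repeatedly to
a smooth member of $|H'|$ shows that $h^0(G)\le(a+1)^2$. We apply this
to $G=K_{X'}-mM(t)$. Because $H\cdot H'>0$, we may take
$a=O(1+m|u_1|+m|u_2|)$, and Serre duality gives
\[
h^2(mM(t))=O\bigl(1+m^2(u_1^2+u_2^2)\bigr).
\]
Summing over the graded pieces, we obtain
\[
\limsup_{m\to\infty}\frac{h^2(E_{k,m}(mN))}{m^2\rank E_{k,m}}=O(k^{-2}).
\]
Since $h^0\ge\chi-h^2$, it follows from~\eqref{eq:chi} that
\[
\liminf_{m\to\infty}\frac{h^0(E_{k,m}(mN))}{m^2\rank E_{k,m}}
\ge\frac{\eta^2h_k^2H^2-O(1)}{8k^2}.
\]
This is positive for large $k$, because $h_k\to\infty$. \qed\smallskip
\medskip

To get an order $k$ that does not depend on the surface, we use two
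facts about a minimal surface $X$ of general type. The first is
Noether's inequality \cite[Chapter~VII]{bhpv}, which gives
\[
c_2\le5K_X^2+36\le41K_X^2.
\]
The second is Bogomolov's vanishing theorem~\cite{bog79} (see also
\cite[Theorem~14.1]{dem97}): for integers $a\ge0$ and $b$,
\begin{equation}\label{eq:bogomolov}
H^0\bigl(X,\Sym^aT_X\otimes\cO_X(bK_X)\bigr)=0\qquad\text{if }a>2b.
\end{equation}

\begin{proposition}\label{prop:minimal}
Suppose that $X$ is minimal of general type and $D=\emptyset$. If
$k=10^5$ and $N=-K_X/4k$, then $E_{k,m}(mN)$ has a nonzero section for
some $m>0$.
\end{proposition}

\noindent{\it Proof.\/} Consider a graded piece~\eqref{eq:graded},
twisted by $mN$, and put $l=\sum l_j$, so that $l\ge m/k$. By the
Clebsch--Gordan formula, its Serre dual is a direct sum of bundles
\[
\Sym^{l-2i}T_X\otimes\cO_X\bigl((1+m/4k-i)K_X\bigr).
\]
If $m>4k$ then $l>2+m/2k$, so these have no sections
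by~\eqref{eq:bogomolov}. Hence $H^2(E_{k,m}(mN))=0$, and it is enough
to show that the limit~\eqref{eq:chi} is positive.

We have $\sum v_{ij}=(h_k-\frac12)K_X$. Since
$L_1^2+L_2^2=K_X^2-2c_2\ge-81K_X^2$, we also have
\[
\sum v_{ij}^2=s_k(K_X^2-2c_2)-\frac{h_k}{2k}K_X^2+\frac1{8k}K_X^2
\ge-\Bigl(81s_k+\frac{h_k}{2k}\Bigr)K_X^2.
\]
For $k=10^5$ one has $12.09<h_k<12.1$. Therefore
$(h_k-\frac12)^2>134.3$, while $81s_k+h_k/2k<133.3$. So
$\langle M^2\rangle>0$ by~\eqref{eq:moments}. \qed\smallskip
\medskip

We can now prove the results stated in the introduction.
\smallskip

\noindent{\it Proof of Theorem~\ref{thm:pairs}.\/} We may assume that
$H$ is very ample and that $\delta$ is rational. Take $k$ and $N$ as in
Proposition~\ref{prop:anysurface} with $\eta=\delta/2$, let $\omega$ be a
nonzero section of $E_{k,m}(mN)$, and put $\epsilon=\delta h_k/8k$. If
$\Gamma$ satisfies the inequalities in the theorem, then
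\[
N\cdot\Gamma\le-\frac{\delta h_k}{4k}H\cdot\Gamma=-2\epsilon\,H\cdot\Gamma.
\]
So $\omega$ annihilates $\Gamma$ by Lemma~\ref{lem:vanishing}. Moreover
$\Gamma$ is rigid, since $\epsilon<\delta$. Theorem~\ref{thm:count} now
gives the result, with $A=7k$. \qed\smallskip

\noindent{\it Proof of Corollary~\ref{cor:integral}.\/} As $K_X+D$ is
big, there is a rational $\delta>0$ such that $K_X+D-\delta H$ is
$\QQ$-linearly equivalent to an effective divisor. Thus
\begin{equation}\label{eq:big}
(K_X+D)\cdot\Gamma\ge\delta\,H\cdot\Gamma
\end{equation}
for all but finitely many curves $\Gamma$, and the first assertion
follows from Theorem~\ref{thm:pairs}.

For the second, let $e_0$ be the negative of the topological Euler
characteristic of $U$. If $\Gamma$ is the closure of the image of a
nonconstant morphism $U\to X\smallsetminus D$, then
$e(\Gamma)\le\max\{e_0,0\}$ by the Riemann--Hurwitz formula. So either
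$e(\Gamma)\le\epsilon\,H\cdot\Gamma$, and Theorem~\ref{thm:pairs} applies,
or else $\Gamma$ belongs to the bounded family of curves with
$H\cdot\Gamma<e_0/\epsilon$. \qed\smallskip

\noindent{\it Proof of Theorem~\ref{thm:main}.\/} Take $D=\emptyset$ and
$k=10^5$, and let $\omega$ be the section given by
Proposition~\ref{prop:minimal}. After discarding finitely many curves we
may assume~\eqref{eq:big} for a very ample $H$. Then $K_X\cdot\Gamma>0$,
and $K_X\cdot\Gamma\le d$ implies $H\cdot\Gamma\le d/\delta$. If also
$4k(2g(\Gamma)-2)<K_X\cdot\Gamma$, then $\Gamma$ is rigid and $\omega$
annihilates it by Lemma~\ref{lem:vanishing}. By
Theorem~\ref{thm:count} there are $O(d^{7k})$ such curves.
\qed

\begin{thebibliography}{99}

\bibitem{acg} P.~Autissier, A.~Chambert-Loir and C.~Gasbarri, On the
  canonical degrees of curves in varieties of general type.
  Geom.\ Funct.\ Anal.\ {\bf 22} (2012), 1051--1061.

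\bibitem{bhpv} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven,
  {\it Compact complex surfaces}, 2nd edition. Springer, Berlin, 2004.

\bibitem{bog77} F.A.~Bogomolov, Families of curves on a surface of
  general type. Dokl.\ Akad.\ Nauk SSSR {\bf 236} (1977), 1041--1044.

\bibitem{bog79} F.A.~Bogomolov, Holomorphic tensors and vector bundles
  on projective varieties. Math.\ USSR Izv.\ {\bf 13} (1979), 499--555.

\bibitem{cry} X.~Chen, E.~Riedl and W.~Yeong, Algebraic hyperbolicity
  of complements of generic hypersurfaces of degree $2n$. Preprint, 2022.

\bibitem{cz} P.~Corvaja and U.~Zannier, Some cases of Vojta's
  conjecture on integral points over function fields.
  J.\ Algebraic Geom.\ {\bf 17} (2008), 295--333.

\bibitem{dem97} J.-P.~Demailly, Algebraic criteria for Kobayashi
  hyperbolic projective varieties and jet differentials. In:
  {\it Algebraic geometry, Santa Cruz 1995}, Proc.\ Sympos.\ Pure
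  Math.\ {\bf 62}, Part~2, 285--360. Amer.\ Math.\ Soc., 1997.

\bibitem{dem11} J.-P.~Demailly, Holomorphic Morse inequalities and the
  Green--Griffiths--Lang conjecture. Pure Appl.\ Math.\ Q.\ {\bf 7}
  (2011), 1165--1207.

\bibitem{dl} G.~Dethloff and S.~Lu, Logarithmic jet bundles and
  applications. Osaka J.\ Math.\ {\bf 38} (2001), 185--237.

\bibitem{elv} J.~Ellenberg, B.~Lawrence and A.~Venkatesh, Sparsity of
  integral points on moduli spaces of varieties.
  Int.\ Math.\ Res.\ Not.\ (2023).

\bibitem{gg} M.~Green and P.~Griffiths, Two applications of algebraic
  geometry to entire holomorphic mappings. In: {\it The Chern Symposium
  1979}, 41--74. Springer, New York, 1980.

\bibitem{jou} J.-P.~Jouanolou, Hypersurfaces solutions d'une \'equation
  de Pfaff analytique. Math.\ Ann.\ {\bf 232} (1978), 239--245.

\bibitem{kop} S.~Kopparty, List-decoding multiplicity codes. Theory
  Comput.\ {\bf 11} (2015), 149--182.

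\bibitem{lang} S.~Lang, Hyperbolic and Diophantine analysis.
  Bull.\ Amer.\ Math.\ Soc.\ {\bf 14} (1986), 159--205.

\bibitem{lm} S.~Lu and Y.~Miyaoka, Bounding curves in algebraic
  surfaces by genus and Chern numbers. Math.\ Res.\ Lett.\ {\bf 2}
  (1995), 663--676.

\bibitem{miy} Y.~Miyaoka, The orbibundle Miyaoka--Yau--Sakai inequality
  and an effective Bogomolov--McQuillan theorem.
  Publ.\ Res.\ Inst.\ Math.\ Sci.\ {\bf 44} (2008), 403--417.

\bibitem{per} J.V.~Pereira, Vector fields, invariant varieties and
  linear systems. Ann.\ Inst.\ Fourier {\bf 51} (2001), 1385--1405.

\bibitem{rr} X.~Roulleau and E.~Rousseau, Canonical surfaces with big
  cotangent bundle. Duke Math.\ J.\ {\bf 163} (2014), 1337--1351.

\bibitem{xu} G.~Xu, Subvarieties of general hypersurfaces in projective
  space. J.\ Differential Geom.\ {\bf 39} (1994), 139--172.

\bibitem{zar} O.~Zariski, Studies in equisingularity I.
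  Amer.\ J.\ Math.\ {\bf 87} (1965), 507--536.

\end{thebibliography}

\end{document}
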